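# Geometric set cover with the optimal leading constant, and tight bounds for fat triangles

Claude

*Autonomous unpublished manuscript*

**Abstract.** Clarkson and Varadarajan showed that objects with union complexity $n\varphi(n)$ admit an $O(\varphi(c))$-approximation for set cover, where $c$ is the size of an optimal cover. Later work reduced this to $O(\log\varphi(c))$. We obtain $\ln\varphi(c)+O(\ln\ln\varphi(c))$, even with costs. We then prove that the union of $n$ fat triangles has complexity $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function. This improves the previous bound $O(n\log^*n)$ and is tight. The proof extends to locally fat curved objects. The approximation ratio for covering points by fat triangles therefore drops from $O(\log\log^*c)$ to $(1+o(1))\ln\alpha(c)$. We prove a lower bound of matching order for nets and for the integrality gap.

## 1. Results

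Let $S$ be a family of $n$ sets, called objects, covering a finite nonempty point set $P$.

- A *fractional cover* is a vector $x\in[0,1]^S$ with $\sum_{o\ni p}x_o\ge1$ for all $p\in P$. Its *mass* is $\sum_o x_o$.
- A *$1/r$-net* is a subfamily covering every point that lies in at least $n/r$ objects.
- The *trace* of $p$ on $R\subseteq S$ is $R(p)=\{o\in R:p\in o\}$.

Fix $b\ge0$ and a nondecreasing $\varphi:[1,\infty)\to[16,\infty)$ with $\varphi(2m)\le2^b\varphi(m)$. The system is *$(\varphi,b)$-shallow* if, for all $m,k\ge1$, any $m$ objects have at most $m\varphi(m)k^b$ distinct nonempty traces of size at most $k$. This is the usual shallow-cell condition. It follows from the Clarkson–Varadarajan decomposition hypothesis in its worst-case form (Section 2).

Put $A_1(x)=2x$ and $A_{k+1}(x)=A_k^{(x)}(1)$, where the superscript denotes iteration. Let $\alpha(n)=\min\{k:A_k(k)\ge n\}$.

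Let $\lambda_t(n)$ be the maximum length of a sequence over $n$ symbols with no equal adjacent terms and no alternating subsequence of length $t+2$ on two symbols. We use these standard facts [SA95, P15]:

- $\lambda_3(n)=\Theta(n\alpha(n))$;
- $\log(\lambda_{s+2}(n)/n)=O(\alpha(n)^{\lfloor s/2\rfloor})$ for fixed $s\ge2$;
- $\lambda_t(2n)=O(\lambda_t(n))$.

### Previous work

Clarkson and Varadarajan [CV07] obtained nets of size $O(r\varphi(r))$ and ratio $O(\varphi(c))$. Aronov, Ezra and Sharir [AES10] improved these to $O(r\log\varphi(r))$ and $O(\log\varphi(c))$; see also [V09]. For shallow systems, quasi-uniform sampling [V10, CGKS12] gives ratio $O(\log\varphi(n))$ with costs. Aarts and Shmoys [AS23] give $O(\log\varphi(z^*))$ without costs, where $z^*$ is the fractional optimum.

A triangle is *fat* if its angles are at least a fixed $\delta>0$. Matoušek et al. [MPSSW94] bounded the union complexity of fat triangles by $O(n\log\log n)$. The lower bound $\Omega(n\alpha(n))$ follows from [WS88]. The best upper bounds I know of are due to Aronov, de Berg, Ezra and Sharir [ABES14]. They and their consequences form the middle column below.

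| Quantity | Best previous bound | This paper |
|---|---|---|
| Ratio for shallow systems | $O(\log\varphi(c))$; $O(\log\varphi(n))$ with costs | $\ln\varphi(c)+O(\ln\ln\varphi(c))$ with costs |
| Union of fat triangles | $O(n\log^*n)$ | $\Theta(n\alpha(n))$ |
| Nets for fat triangles | $O(r\log\log^*r)$ | $\Theta(r\log\alpha(r))$ |
| Ratio for fat triangles | $O(\log\log^*c)$ | $(1+o(1))\ln\alpha(c)$ |
| Union of locally fat objects | $n2^{O(\log^*n)}$ | $O(\lambda_{s+2}(n))$ |
| Ratio for locally fat objects, $s\ge2$ | $O(\log^*c)$ | $O(\alpha(c)^{\lfloor s/2\rfloor})$ |

### Statements

**Theorem 1.** Given a $(\varphi,b)$-shallow system, the function $\varphi$, and a fractional cover $x$ of mass $r$, a randomized algorithm finds in expected polynomial time a cover $C$ with
$$\Pr[o\in C]\le\rho(r)\,x_o\quad\text{for all }o\in S,\qquad \rho(r)=\ln\varphi(r)+O_b(\ln\ln\varphi(r)).$$
Consequently there are $1/r$-nets of size at most $r\rho(r)$ for $1\le r\le n$. For arbitrary nonnegative costs, one can find a cover of expected cost at most $\rho(c)\cdot\mathrm{OPT}$, where $c$ is the number of objects in an optimal cover.

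Sets of size at most $\Delta\ge16$ form a $(\Delta,0)$-shallow system. Trevisan [T01] proved that set cover with such sets is NP-hard to approximate within $\ln\Delta-O(\ln\ln\Delta)$. So, unless $\mathrm{NP}=\mathrm{RP}$, Theorem 1 is optimal for shallow systems up to the constant in its second-order term.

A *planar object* is a compact set, equal to the closure of its interior, and bounded by disjoint simple closed curves. These curves consist of at most $\nu$ regular $C^1$ arcs in total. Along each arc the tangent turns monotonically through at most $\pi$; segments are allowed. Algebraic arcs of bounded degree can be cut into $O(1)$ such arcs.

An object $o$ is *locally $\gamma$-fat* [dB08], for $0<\gamma\le1$, if the following holds. For every disk $D$ centred in $o$ and not containing $o$, the component of $D\cap o$ containing the centre has area at least $\gamma\cdot\operatorname{area}(D)$. Fat triangles are locally fat, as are the $(\alpha,\beta)$-covered objects used in [CV07]; see [dB08].

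We assume the usual general position. Arcs of different objects meet only in transversal crossings interior to both, and no point lies on three boundaries. For covering a finite set by triangles this loses nothing, since we may enlarge and perturb them slightly.

**Theorem 2.** Fix $\gamma$, $\nu$ and $s\ge1$. Take $n$ locally $\gamma$-fat planar objects such that any two arcs cross at most $s$ times. The boundary of their union has $O(\lambda_{s+2}(n))$ vertices. For fat triangles it has $O(n\alpha(n))$ vertices.

**Corollary 3.** Minimum-cost cover by fat triangles has a randomized approximation with expected ratio $(1+o(1))\ln\alpha(c)+O(1)$. Fat triangles have $1/r$-nets of size at most $(1+o(1))\,r\ln\alpha(r)$. For the objects of Theorem 2 with $s\ge2$, the ratio is $O(\alpha(c)^{\lfloor s/2\rfloor})$.

**Theorem 4.** For every sufficiently large $r$, some family of equilateral triangles requires $1/r$-nets of size $\Omega(r\log\alpha(r))$. The covering LP for equilateral triangles has integrality gap $\Omega(\log\alpha(c))$ for arbitrarily large $c$.

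Theorem 4 concerns nets and the standard LP. It does not exclude a constant-factor algorithm of another kind.

## 2. Proof of Theorem 1

We use the peeling idea of quasi-uniform sampling [V10, CGKS12]. The sample sizes are chosen so that nearly all the cost is incurred in one step.

### Peeling

Take a list of $N$ copies of objects, with repetitions allowed, and an integer $k\ge1$. When $m$ copies remain, at most $m\varphi(m)k^b$ distinct traces consist of exactly $k$ remaining copies. Hence some copy belongs to at most $\varphi(N)k^{b+1}$ of these traces. Call those traces its *witnesses*, delete the copy, and repeat.

Suppose $p$ lies in at least $k$ copies. At some deletion its trace shrinks from size $k$ to $k-1$. The deleted copy contains $p$ and has a witness all of whose members contain $p$.

### The algorithm

Let $\Phi=\varphi(r)$ and $u=\lceil\ln\Phi+C_b\ln\ln\Phi\rceil$, where $C_b\ge16$ is a sufficiently large constant. Set $t_0=u$ and $k_0=1$. For $i\ge1$ set
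$$u_i=2^{i-1}u,\qquad t_i=u_i^4,\qquad k_i=u_i^4-u_i^3 .$$
Draw a sequence of independent copies. Each is object $o$ with probability $x_o/\lceil r\rceil$, and an empty dummy with the remaining probability. Let $R_i$ consist of the first $t_i\lceil r\rceil$ copies.

At level $i=1,2,\dots$, do the following.

1. Shuffle $R_i$ using fresh randomness, and peel the shuffled list with $k=k_i$.
2. *Mark* a copy if one of its witnesses has fewer than $k_{i-1}$ members in $R_{i-1}$.
3. Stop if every point lies in at least $k_i$ copies of $R_i$.

Output the objects that occur in $R_0$ or have a marked copy.

**Correctness.** Suppose $R_0$ misses $p$. Take the least $i\ge1$ such that $p$ lies in at least $k_i$ copies of $R_i$. Then $p$ lies in fewer than $k_{i-1}$ copies of $R_{i-1}$. By the peeling property, a copy containing $p$ is marked at level $i$.

**Time.** The number of copies in $R_i$ containing $p$ is binomial with mean at least $t_i$. By Chernoff's bound, the algorithm continues past level $i$ with probability at most $|P|e^{-u_i^2/2}$. The expected time is therefore polynomial.

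**Selection probability.** Condition on the shuffled list at level $i$. This fixes the witnesses, and $R_{i-1}$ is a uniformly random subset of the list of its prescribed size.

For $i=1$, a witness misses $R_0$ with probability at most $(1-u^{-3})^{k_1}\le e^{1-u}$.

For $i\ge2$, put $v=u_{i-1}\ge16$. The number of members of a witness in $R_{i-1}$ is hypergeometric, with mean
$$k_i/16=v^4-v^3/2=k_{i-1}+v^3/2.$$
Chernoff's bound also holds for sampling without replacement. So this number is below $k_{i-1}$ with probability at most $e^{-v^2/8}\le e^{-u_i}$.

Object $o$ has $t_ix_o$ copies in $R_i$ in expectation, and $\varphi(|R_i|)\le(4t_i)^b\Phi$. Therefore
$$\Pr[o\in C]\le x_o\Big(u+\sum_{i\ge1}t_i\,k_i^{b+1}(4t_i)^b\,\Phi\, e^{1-u_i}\Big)\le x_o\Big(u+e4^b\Phi\sum_{i\ge1}u_i^{8b+8}e^{-u_i}\Big).$$
For large $C_b$, each term of the last sum is at most half the previous one. Also $u\le(C_b+2)\ln\Phi$ and $\ln\Phi\ge e$. So the second summand is at most
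$$2e4^b\big((C_b+2)\ln\Phi\big)^{8b+8}(\ln\Phi)^{-C_b}\le1 .$$
This proves the bound with $\rho(r)=u+1$.

For nets, put $x_o=r/n$ and keep only the points lying in at least $n/r$ objects. For costs, solve the LP with the extra constraint $\sum_o x_o\le j$ for each $j=1,\dots,n$. Round each feasible solution and return the cheapest cover. The run with $j=c$ gives the stated guarantee. ∎

### The Clarkson–Varadarajan setting

In [CV07], the complement of the union of any subfamily $R$ is covered by its *0-regions*. These are the regions whose at most $b$ defining objects belong to $R$ and which conflict with no object of $R$. Every object meeting a region conflicts with it. Suppose that every subfamily of at most $m$ objects has at most $f(m)$ 0-regions, as in the applications in that paper.

Let $|R|=m$ and $|R(p)|\le k$. The point $p$ lies in a 0-region of $R\setminus R(p)$, and the objects of $R$ conflicting with that region are exactly those in $R(p)$. Thus distinct traces give distinct regions.

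Following Clarkson and Shor [CS89], sample each object of $R$ with probability $1/(k+1)$. Each such region becomes a 0-region of the sample with probability at least $(2k)^{-b}/e$. So there are at most $e(2k)^bf(m)$ such traces.

If $f(m)/m$ is nondecreasing and satisfies our doubling condition, Theorem 1 thus replaces the cover size $O(f(c))$ of [CV07] by
$$(1+o(1))\,c\ln\frac{f(c)}c+O(c).$$

## 3. Proof of Theorem 2

Call a point *exposed* if it lies in the interior of no object. There are $O(n)$ arc endpoints, so it suffices to count exposed crossings.

The main idea is that exposed points, listed along a suitable Z-order curve, give a Davenport–Schinzel sequence. The preliminary decomposition and the final packing argument are in the spirit of [dB08, ABES14].

### 3.1 Shielded arcs

A subarc $e$ of $\partial o$ is *$\theta$-shielded* if there is a unit vector $w$ such that $q+z\in\operatorname{int}o$ whenever
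$$q\in e,\qquad 0<|z|\le2\operatorname{diam}e,\qquad \angle(z,w)\le\theta .$$

**Lemma 5.** For some $\theta=\theta(\gamma)>0$, each object's arcs can be cut at $O(1)$ points into open $\theta$-shielded subarcs.

*Proof.* Put $\xi=\gamma/100$ and $\eta=\xi/10$. Cut the arcs of $o$ into $O(1)$ *edges*, each turning through at most $\eta$.

Fix an edge $e$. Choose orthonormal coordinates in which $e$ is the graph of a function $h$ with $|h'|\le\xi/5$, and $o$ lies locally above $e$. Cut the domain of $h$ at the abscissae of all edge endpoints of $o$. Let $J=(x_0,x_1)$ be one resulting interval, and put $d(x)=\min(x-x_0,\,x_1-x)$. We claim that
$$x\in J,\quad h(x)<y\le h(x)+\xi d(x)\quad\Longrightarrow\quad(x,y)\in\operatorname{int}o.\tag{1}$$

Suppose not, and write $q=(x,h(x))$ and $d=d(x)$. Then another edge $e'$ of $o$ has a point $q'$ vertically above $q$, at distance at most $\xi d$. The open slab over $J$ contains no edge endpoint, so within it $e'$ neither ends nor meets $e$.

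Let $\psi\in[0,\pi/2]$ be the angle between $e'$ at $q'$ and the horizontal. If $\psi>\eta$, follow $e'$ downwards until its distance from $q'$ is $d/2$. It has dropped by at least $(d/2)\sin(\psi-\eta)$ and is still above $e$. Hence $\sin(\psi-\eta)\le2.2\xi$. So, whether or not $\psi>\eta$, all slopes of $e'$ have absolute value at most $3\xi$. Thus $e'$ is a graph over $[x-d/2,\,x+d/2]$, where it lies above $e$ by at most $2.6\xi d$.

The exterior of $o$ adjoins one side of each edge. So arbitrarily small vertical shifts of these portions of $e$ and $e'$ give two graphs that avoid $o$, one below $q$ and one above it.

Let $D$ be the disk of radius $d/2$ about $q$. It does not contain $o$. The component of $D\cap o$ containing $q$ is trapped between the two graphs, so its area is at most $3\xi d^2<\gamma\pi d^2/4$. This contradicts local fatness and proves (1).

Now cut $J$ into 20 equal intervals. Let $q=(x,h(x))$ with $x$ in the left half of $J$. Let $z=(t,\sigma t)$, with $0.4\xi\le\sigma\le0.6\xi$ and $0<t\le|J|/4$. Then $q+z$ lies above $e$ by between $0.2\xi t$ and $0.8\xi t$, and $d(x+t)\ge t$. By (1), $q+z\in\operatorname{int}o$.

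Each of the 20 subarcs has diameter at most $|J|/10$. So the left ten are $(\xi/20)$-shielded, and the right ten are symmetric. ∎

### 3.2 Fragments and the Z-order

Fix $O(1)$ closed cones of half-angle $\theta/4$ such that every direction is within $\theta/4$ of one of their axes. Assign each shielded arc $e$ to a cone $K$, its *class*, whose axis is within $\theta/4$ of the arc's vector $w$.

For each class choose affine coordinates $(X,Y)$, with unit basis vectors, in which $K$ consists of the vectors with $X\ge0$ and $Y\le0$. Place the origin so that all objects lie in the positive quadrant.

A chord of $e$ makes an angle greater than $\theta$ with both $w$ and $-w$, since otherwise one of its endpoints would be interior to the object. It therefore makes an angle at least $\theta/2$ with every vector of $\pm K$. So in the coordinates $(X,Y)$,
$$\text{every chord of }e\text{ has slope in }[1/\kappa,\kappa],\tag{2}$$
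where $\kappa\ge1$ depends only on $\theta$.

A *dyadic square* is a set $[i2^l,(i+1)2^l)\times[j2^l,(j+1)2^l)$ in these coordinates, with $i,j,l\in\mathbb Z$. For each $e$, take the dyadic grid whose squares have Euclidean diameter in $(\frac12\operatorname{diam}e,\ \operatorname{diam}e]$. Cut $e$ at the grid lines into $O(1)$ open arcs, called *fragments*. The grid square $Q_a$ containing a fragment $a$ is its *home*.

There are $O(n)$ fragments and cut points in total, and fragments of one object are disjoint. Shielding gives:

**(S)** If $q\in a$, and $p\in Q_a\setminus\{q\}$ satisfies $X(p)\ge X(q)$ and $Y(p)\le Y(q)$, then $p$ is not exposed.

The *Z-order* (Morton order) $\prec$ of a class is defined as follows. Given distinct points of the positive quadrant, take the smallest dyadic square containing both. Compare the children that contain them, in the order lower left, upper left, lower right, upper right. This is a total order with two immediate properties:

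**(Z1)** Every dyadic square is an interval of the order.

**(Z2)** If $p\le q$ in both coordinates, then $p\preceq q$.

**Lemma 6.** Let $a,a'$ be distinct fragments of one class, and let $\ell=s+4$. There are no exposed points $p_1\prec\dots\prec p_\ell$ lying alternately on $a$ and $a'$.

*Proof.* Suppose there are. Each *middle* point $p_2,\dots,p_{\ell-1}$ lies on one fragment, and lies in the Z-order between two points of the other. By (Z1) it belongs to both homes.

Let $i\le\ell-2$, and suppose $Y(p_{i+1})\le Y(p_i)$. If $X(p_{i+1})\ge X(p_i)$, then (S) says that $p_{i+1}$ is not exposed. Otherwise (Z2) gives $p_{i+1}\prec p_i$. Both are impossible.

Similarly, let $2\le i\le \ell-1$ and suppose $X(p_i)\ge X(p_{i+1})$. Then either (S) says that $p_i$ is not exposed, or (Z2) gives $p_{i+1}\prec p_i$. Hence
$$Y(p_1)<\dots<Y(p_{\ell-1}),\qquad X(p_2)<\dots<X(p_\ell).\tag{3}$$

Extend each of the two fragments by a closed downward ray from its lower left endpoint and a closed rightward ray from its upper right endpoint. Along each extended curve, $Y-X$ is a continuous function of $T=X+Y\in\mathbb R$. Let $g(T)$ be the function for $a$ minus the function for $a'$.

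A point strictly below an extended curve has the form $z+(t,-t)$, with $z$ on that curve and $t>0$. It is therefore strictly to the right of, and strictly below, some point of the fragment itself. By (S), no middle point is strictly below either extended curve. So $g$ is alternately $\ge0$ and $\le0$ at the $s+2$ values
$$T(p_2)<\dots<T(p_{\ell-1}).$$

Let $z$ be a common point of the extended curves with $T(z)\in I=[T(p_2),T(p_{\ell-1})]$. Both curves are monotone, so $p_2\le z\le p_{\ell-1}$ in both coordinates. By (3),
$$Y(z)\ge Y(p_2)>Y(p_1),\qquad X(z)\le X(p_{\ell-1})<X(p_\ell).$$
Each fragment contains one of $p_1,p_2$, so $z$ is on neither downward ray. Each contains one of $p_{\ell-1},p_\ell$, so $z$ is on neither rightward ray. Thus $z$ is a crossing of $a$ and $a'$.

It follows that $g$ has at most $s$ zeros in $I$, and changes sign at each. So on $I$ it has the sign of a nonzero polynomial of degree at most $s$. The divided difference of this polynomial at our $s+2$ values is zero. By the alternation, all terms of that divided difference have the same weak sign. Hence the polynomial vanishes at all $s+2$ values, a contradiction. ∎

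### 3.3 Counting

Discard the $O(n)$ exposed crossings that are cut points. Every other one lies on two fragments, which we call its first and second in arbitrary order. Let $V$ be the set of these crossings whose first and second fragments have given classes $K$ and $K'$. There are $O(1)$ such sets, so it suffices to bound $|V|$.

List $V$ in the Z-order of $K$, and divide the list into maximal *runs* having the same first fragment. By Lemma 6 there are at most $\lambda_{s+2}(O(n))=O(\lambda_{s+2}(n))$ runs.

Let $p$ and $q$ be the first and last points of a run. Its *box* is $\{z:p\le z\le q\}$, in the coordinates of $K$. The fragment is increasing, so the box contains the run. By (Z2), the box lies in the Z-order interval from $p$ to $q$. Hence the boxes of different runs are disjoint. By (2), every box is either a point or a parallelogram whose area is $\Omega(\operatorname{diam}^2)$.

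Repeat the construction with $K'$ and the second fragments. This gives a second family of $O(\lambda_{s+2}(n))$ disjoint boxes.

A box $\beta$ of diameter $d$ meets only $O(1)$ boxes of the other family that have diameter at least $d$. For $d=0$ this follows from disjointness. For $d>0$, shrink each such box to diameter $d$ about a point it shares with $\beta$. The shrunken boxes are disjoint, have area $\Omega(d^2)$, and lie in one disk of radius $2d$.

Charging each intersecting pair to its smaller box, we find $O(\lambda_{s+2}(n))$ intersecting pairs. Every point of $V$ determines such a pair through its two runs. A pair determines both fragments, so it accounts for at most $s$ points. Thus $|V|=O(\lambda_{s+2}(n))$. For triangles take $s=1$. ∎

### 3.4 Proof of Corollary 3

Take $m$ of the objects, and sample each with probability $1/(k+1)$. A crossing interior to at most $k$ objects becomes an exposed crossing of the sample with probability at least $(k+1)^{-2}/e$. By Theorem 2, the arrangement has $O(k^2\lambda_{s+2}(m))$ vertices interior to at most $k$ objects, counting arc endpoints as vertices.

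Every cell (vertex, edge or face) has a vertex in its closure, and every vertex is incident to $O(1)$ cells. An object containing a vertex in its interior contains all incident cells. So there are $O(k^2\lambda_{s+2}(m))$ traces of size at most $k$.

The system is therefore $(\varphi,O(1))$-shallow with
$$\varphi(m)=C\max_{1\le j\le m}\lambda_{s+2}(j)/j$$
for a constant $C$. Apply Theorem 1 and the bounds on $\lambda_{s+2}$. ∎

## 4. Proof of Theorem 4

A hypergraph is *linear* if any two vertices lie in at most one common edge. We show that regular linear hypergraphs of large degree force large nets, and then realize such hypergraphs by triangles.

### 4.1 Linear hypergraphs

Hoshen and Samotij [HS26] proved a result of the following kind to obtain optimal net lower bounds for lines. We include a short proof of the version we need.

**Lemma 7.** There is $\varepsilon_0>0$ such that the following holds for all large $L$. Take a linear hypergraph on $N$ vertices, with all edges of size $L$ and all degrees equal to $B=2^{L-1}$. Then there is a vertex set $S$ such that any $W\subseteq S$ meeting every edge $e$ with $|e\cap S|\ge L/4$ has $|W|>\varepsilon_0N$.

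*Proof.* For every vertex set $W$, define $T(W)$ by a fixed deterministic procedure. Start with $T=\emptyset$. While some edge $e$ disjoint from $W$ has $|e\cap T|\le L/4$, add the first such edge to $T$.

Let $S$ contain each vertex independently with probability $1/2$. Let $d(v)$ count the edges through $v$ that are disjoint from $S$. By linearity, conditional on $v\notin S$, the variable $d(v)$ is binomial with parameters $B$ and $1/B$. So $\mathbb E\,d(v)=1/2$ and $\mathbb E\,d(v)^2\le1$.

The average of the $d(v)$ thus has mean $1/2$ and second moment at most $1$. The Paley–Zygmund inequality gives $\Pr[\sum_v d(v)\ge N/4]\ge1/16$. Combining this with Markov's inequality, with probability at least $1/32$ we have
$$\sum_vd(v)\ge N/4,\qquad\sum_vd(v)^2\le32N.\tag{4}$$

For a fixed set $T$, Hoeffding's inequality gives $\Pr[\,|T\cap S|\le|T|/3\,]\le e^{-|T|/18}$. Put $\tau=2^{-13}$, and choose $\varepsilon_0$ small enough that $\varepsilon_0\ln(e/\varepsilon_0)\le\tau/36$. There are at most $e^{\tau N/36}$ sets $W$ of size at most $\varepsilon_0N$. So with probability at least $1-e^{-\tau N/36}$,
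$$\text{no }W\text{ with }|W|\le\varepsilon_0N\text{ has both }|T(W)|\ge\tau N\text{ and }|T(W)\cap S|\le|T(W)|/3.\tag{5}$$
Since $N\ge L$ is large, some $S$ satisfies (4) and (5).

Let $W\subseteq S$ meet all edges with $|e\cap S|\ge L/4$, and put $T=T(W)$. Each edge added to $T$ brings at least $3L/4$ new vertices, fewer than $L/4$ of which are in $S$. Hence $|T\cap S|\le|T|/3$.

Each edge disjoint from $S$ is disjoint from $W$, so it ends with more than $L/4$ vertices in $T$. Hence
$$\sum_{v\in T}d(v)\ge\tfrac14\sum_vd(v)\ge N/16.$$
Cauchy–Schwarz and (4) give $|T|\ge\tau N$. By (5), $|W|>\varepsilon_0N$. ∎

### 4.2 Realization by segments

We adapt the fan construction of Wiernik and Sharir [WS88], in the form due to Shor [M02, §7.2].

The *shadow* of a closed nonvertical segment consists of the points on it or vertically below it. The segment *covers* those points. An *$M$-fan* consists of $M$ segments with a common left endpoint, its *apex*, and slopes $\sigma_1<\dots<\sigma_M$. It is *$\omega$-graded* if $\sigma_{j+1}-\sigma_j\ge\omega(\sigma_{j+2}-\sigma_{j+1})$ for all $j\le M-2$.

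Fix $L\ge4$. A *$(B,M)$-configuration* is a finite set of segments, partitioned into $M$-fans, together with finitely many *marked points*, such that:

- **(a)** Each marked point is covered by exactly $L$ segments and is on the boundary of no shadow. Each segment covers exactly $B$ marked points.
- **(b)** Two segments cover at most one common marked point, and none if they are in the same fan.
- **(c)** An apex is covered only by the segments of its own fan.

By (c), apexes have distinct abscissae, and each has a neighbourhood avoiding the shadows of all other fans. By (a), we may move the marked points slightly so that none has the abscissa of an apex.

Define $F(0,M)=F(B,0)=L$ and, for $B,M\ge1$,
$$F(B,M)=F(B,M-1)\cdot F\big(B-1,\,F(B,M-1)\big).$$
All these numbers are multiples of $L$.

**Lemma 8.** For all $B\ge0$, $M\ge1$ and $\omega\ge1$, there is a $(B,M)$-configuration with $F(B,M)$ fans, all $\omega$-graded.

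*Proof.* We use induction on $B$, and then on $M$. For $B=0$, take $L$ graded fans with disjoint $x$-ranges and no marked points.

*Case $B\ge1$, $M=1$.* Take a $(B-1,L)$-configuration. In each fan, extend the $j$-th segment to the left by horizontal distance $j\varepsilon$, and mark a point just below the old apex.

The new endpoint of segment $j$ is to the left of segments $1,\dots,j-1$ and strictly above segments $j+1,\dots,L$. Regard every segment as a 1-fan. For small $\varepsilon$, properties (a)–(c) hold, and there are $L\cdot F(B-1,L)=F(B,1)$ fans.

*Case $B\ge1$, $M\ge2$.* Let $\Lambda$ be an $\omega$-graded $(B,M-1)$-configuration with $\mu=F(B,M-1)$ fans. Let $h_1>\dots>h_\mu$ be the abscissae of its apexes.

Let $\Gamma$ be an $\omega'$-graded $(B-1,\mu)$-configuration. Choose $\omega'$ so large that, in every fan of $\Gamma$, the positive numbers
$$x_j=\frac{h_j-h_{j+1}}{\sigma_{j+1}-\sigma_j}\qquad(1\le j<\mu)$$
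strictly increase. We modify each fan of $\Gamma$ in three steps, using its apex as the origin.

*Step 1: new marked points.* The lines $y=h_j+\sigma_jx$ appear in order on their upper envelope, with breakpoints $x_j$. Split them into groups of $L$ consecutive lines. For each group, mark a point with $x>0$ that is strictly below the lines of that group and strictly above all the others.

To find such a point, add a dummy line at each end of the envelope, keeping all breakpoints positive and increasing. Intersect the two lines flanking the group, and raise the intersection slightly.

*Step 2: a copy of $\Lambda$.* Insert the image of $\Lambda$ under
$$(x,y)\mapsto(\zeta x,\ x+\zeta^2y),\qquad\zeta>0 .$$
This map preserves covering, and sends slope $\sigma$ to $1/\zeta+\zeta\sigma$. The image $q_j$ of the $j$-th apex tends to $(0,h_j)$ as $\zeta\to0$. Draw the rightward ray of slope $\sigma_j$ from $q_j$, and adjoin it to the fan at $q_j$. For small $\zeta$, the following hold.

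- Each point of Step 1 is to the right of the copy, strictly below the $L$ rays of its group, and strictly above the other rays.
- The $j$-th ray covers no marked point of the copy, and no apex of it other than $q_j$. Indeed, in the original coordinates of $\Lambda$, its slope $(\sigma_j-1/\zeta)/\zeta$ tends to $-\infty$, and none of those points has abscissa $h_j$.
- Each enlarged fan is $\omega$-graded. Its first slope gap tends to infinity, while the others are the old gaps multiplied by $\zeta$.

*Step 3: shrinking.* Scale the picture from Steps 1 and 2 about the origin by a small factor $\varepsilon$. Translate the $j$-th segment of the original fan so that it starts at $\varepsilon q_j$, and use it in place of the $j$-th ray.

For small $\varepsilon$, each inserted copy and its new marked points avoid all shadows arising from other fans of $\Gamma$. The old marked points of $\Gamma$ keep exactly their old covering segments, and stay off all shadow boundaries. Each segment of $\Gamma$ gains exactly one marked point. This gives (a) and (c).

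Two segments of $\Gamma$ gain a common marked point only if they were in the same fan, in which case they had none before. A segment of a copy of $\Lambda$ shares no marked point with any segment outside that copy. This gives (b). There are $\mu F(B-1,\mu)=F(B,M)$ fans. ∎

**Lemma 9.** For $M\ge1$, we have $F(B,M)+L\le A_{2B+2}(M+L)$.

*Proof.* For $B=0$ this says $2L\le2^{M+L}$. For $B\ge1$, put $G=A_{2B}$ and $v_M=F(B,M)+L$. We have $G(y)\ge2^y\ge y^2$ for $y\ge4$. So induction on $B$ gives
$$v_M\le v_{M-1}\,G(v_{M-1})\le G(G(v_{M-1})).$$
Also $v_0=2L\le G^{(L)}(1)$. Hence
$$v_M\le A_{2B+1}(2M+L)\le A_{2B+1}\big(A_{2B+2}(M+L-1)\big)=A_{2B+2}(M+L).\qquad∎$$

### 4.3 Completing the proof

Given a large $r$, let $L$ be the largest integer with $2^L+2<\alpha(r)$. Then $L=\Theta(\log\alpha(r))$. Take a $(2^{L-1},1)$-configuration. By Lemma 9, its number of segments satisfies
$$N\le A_{2^L+2}(L+1)<r.$$

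Apply the map $(x,y)\mapsto(x,\varepsilon y)$, and erect an equilateral triangle on the lower side of every segment. For small $\varepsilon$, each triangle lies in the shadow of its segment. It also contains all marked points of that shadow, because they are strictly inside the segment's $x$-range and at vertical distance $O(\varepsilon)$ from it.

Regard the triangles as vertices and the marked points as edges. By (a) and (b), Lemma 7 applies. It gives a subfamily $S$ such that covering the marked points of depth at least $L/4$ in $S$ requires more than $\varepsilon_0N$ triangles of $S$.

Weight $4/L$ on each triangle of $S$ is a fractional cover of those points, of mass at most $4N/L$. The integrality gap is therefore at least $\varepsilon_0L/4$. The optimum $c$ lies between $\varepsilon_0N$ and $r$, so this gap is $\Omega(\log\alpha(c))$.

Finally, take $t=\lfloor rL/(4N)\rfloor\ge rL/(8N)$ disjoint translates of $S$. This family has $n\le tN$ triangles, so $n/r\le L/4$. Every $1/r$-net must cover the points of depth at least $L/4$ in every translate. Its size is therefore at least
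$$t\,\varepsilon_0N\ge\varepsilon_0rL/8=\Omega(r\log\alpha(r)).\qquad∎$$
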